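\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\su}{\operatorname{SU}_2}
\newcommand{\g}{\mathfrak g}
\newcommand{\mo}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\ft}{\mathfrak t}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ep}{\varepsilon}

\title{The state of every knot is Lagrangian\\
\large Colored Jones polynomials and $\su$-representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
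\maketitle

\begin{abstract}
Charles and March\'e conjectured that the vector attached to a knot exterior by $\su$ Chern--Simons theory concentrates, at large level, on the character variety of the knot. They also predicted that it is a Lagrangian state, whose phase is the Chern--Simons invariant and whose symbol is a square root of the Reidemeister torsion. We prove their three conjectures for every knot in $S^3$.

This gives complete asymptotic expansions of the colored Jones polynomials when the color is proportional to the level. It also shows that the torsion obeys the transport equations defined by the $q$-difference relations, as had been observed for the figure eight and torus knots.
\end{abstract}

\section{Introduction}

In Witten's quantum field theory \cite{Wi}, the Jones polynomial of a knot $K$ at level $k$, colored by the $n$-dimensional representation of $\su$, is proportional to an integral over connections
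$$\int \tr_n\bigl(\operatorname{Hol}_K(A)\bigr)\,\CS(A)^k\;\mathcal DA .$$
When $n$ and $k$ tend to infinity at the same rate, the trace oscillates as fast as the Chern--Simons term. The stationary points are then the flat connections on the exterior $E_K$ whose holonomy around a meridian has eigenvalues $e^{\pm i\pi n/k}$. One expects each of them to contribute to an asymptotic expansion, through its Chern--Simons invariant and its Reidemeister torsion. This is the unitary part of the generalized volume conjecture. We prove it for all knots.

Let $J_n\in\Z[t^{\pm1}]$ be the colored Jones polynomial of $K$, normalized to be $(t^{2n}-t^{-2n})/(t^2-t^{-2})$ for the unknot, and let $\Delta$ be the Alexander polynomial. Let $\mo(E_K)$ be the space of representations $\rho:\pi_1(E_K)\to\su$ up to conjugation. The \emph{angle} of an element of $\su$ with trace $2\cos x$ is the number $x\in[0,\pi]$, and $\theta(\rho)$ denotes the angle of a meridian. We call $\rho$ \emph{regular} if $H^1_\rho=H^1(E_K,\Ad_\rho)$ has dimension one. For a non-central abelian representation this means $\Delta(e^{2i\theta})\neq0$. Near a regular point, $\mo(E_K)$ is a smooth curve and the torsion $\T$ is a density on it.

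\begin{theo}\label{th:jones}
Let $K$ be any knot in $S^3$. Let $I\subset(0,\pi)$ be a compact interval such that every $\rho$ with $\theta(\rho)\in I$ is regular and has $\theta$ as a local coordinate. Then, uniformly for $\theta=\pi n/k\in I$,
$$\sin\Bigl(\frac\pi k\Bigr)J_n\bigl(-e^{i\pi/2k}\bigr)=\sum_{\theta(\rho)=\theta}e^{im(\rho)\frac\pi4}\,k^{d(\rho)}\,a(\rho,k)\,\CS(\rho)^k+O(k^{-\infty}).$$
Here $m(\rho)$ is a locally constant integer, and $a(\cdot,k)$ has an expansion $a_0+k^{-1}a_1+\cdots$ with smooth coefficients. Moreover
$$\begin{array}{lll}
d(\rho)=0,& a_0(\rho)=\sin\theta/|\Delta(e^{2i\theta})|&\text{if $\rho$ is abelian,}\\[2pt]
d(\rho)=\frac12,& a_0(\rho)=2^{-7/4}\bigl(\T(\rho)/|d\theta|\bigr)^{1/2}&\text{if $\rho$ is irreducible.}
\end{array}$$
\end{theo}

The invariant $\CS(\rho)$ belongs to a line bundle $L_{\CS}$ over the moduli space $\mo(\Sigma)$ of the peripheral torus. In the theorem, its $k$-th power is turned into a number by parallel transport to the abelian representation along the circle $\theta=\pi n/k$.

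We will deduce Theorem \ref{th:jones} from a finer statement, which is local in $\mo(\Sigma)$. Charles and March\'e \cite{CM1,CM2} assemble the colored Jones polynomials at level $k$ into the \emph{knot state} $Z_k(E_K)$. It is a holomorphic section of $L_{\CS}^k\otimes\delta$, where $\delta$ is a half-form bundle. Let $r:\mo(E_K)\to\mo(\Sigma)$ be the restriction map.

\begin{theo}\label{th:main}
Let $K$ be any knot in $S^3$ and let $x\in\mo(\Sigma)$.
\begin{enumerate}
\item[(i)] If $x\notin r(\mo(E_K))$, then $Z_k(E_K)=O(k^{-\infty})$ near $x$.
\item[(ii)] If $r^{-1}(x)$ is a single regular irreducible representation, then near $x$
$$Z_k(E_K)=e^{im\frac\pi4}\,\frac{k^{3/4}}{4\pi^{3/4}}\,F^k g(\cdot,k)+O(k^{-\infty}).$$
Here $m$ is an integer. The section $F$ of $L_{\CS}$ equals $\CS$ on $r(\mo(E_K))$ and is holomorphic to infinite order along this curve. The section $g(\cdot,k)$ of $\delta$ has an expansion $g_0+k^{-1}g_1+\cdots$ in the smooth topology, with $r^*g_0^2=\pm\T$.
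\item[(iii)] If $r^{-1}(x)$ is a single abelian representation, regular or central, the same holds with $k^{1/4}/(2^{3/2}\pi^{3/4})$ in place of $k^{3/4}/(4\pi^{3/4})$.
\end{enumerate}
Thus Conjectures 4.1, 4.2 and 4.3 of \cite{CM2} hold for every knot.
\end{theo}

These conjectures were proved for torus knots by Charles \cite{C1}. They were proved for the figure eight knot in \cite{CM1,CM2}, up to a factor $1+O(k^{-1})$ in (ii). For an arbitrary knot, Rozansky \cite{Ro} constructed the abelian series formally, and Garoufalidis and L\^e \cite{GL2} proved that it is the asymptotic expansion of $J_n$ when $n/k$ is small. In that range there is no irreducible representation.

Among related results, Detcherry \cite{De2} computed the asymptotics of pairings of basis vectors under genericity assumptions on the colors. Charles \cite{C2} and Andersen--Petersen \cite{AP} treated traces of mapping classes acting on the quantization of smooth moduli spaces. For Witten's conjecture on closed Seifert manifolds, see \cite{C3,AHLMSS}.

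Theorem \ref{th:main} removes the conjectural hypotheses from Theorems 4.5 and 4.6 of \cite{CM2}, which concern Dehn fillings. It also has consequences for the $q$-difference relations satisfied by $J_n$. Their classical limits vanish along the arcs described in (ii), as the AJ conjecture predicts, and the torsion satisfies the associated transport equation (Corollary \ref{cor:transport}). We do not compute the integers $m$, and at non-regular representations we only locate the microsupport.

The known cases rest on an explicit formula or an explicit recursion for $J_n$. We start instead from a presentation of $K$ as a closed braid. Then $J_n$ is a weighted trace of a unitary operator, and the representations of the knot group are the fixed points of the braid, as in the work of Lin \cite{Li}. We want to apply the trace formula for Fourier integral operators, an idea which goes back to Jeffrey \cite{Je}. There are two obstacles.

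The first is that the moduli spaces involved are singular, and the abelian representation is one of their singular points. The usual bases give a pseudodifferential calculus only over the interior of a polytope, see \cite{MP,De1}. We add to the braid an unlinked auxiliary strand. This does not change the invariant. But for a generic choice of two colors it moves any given non-central representation, abelian or not, to the interior of the polytope. Commutator estimates in the skein algebra then show that the boundary of the polytope is negligible.

The second obstacle is normalization. The operator of an elementary braid intertwines some explicit Wilson lines. This makes it a Fourier integral operator, but only up to an unknown scalar depending on $n$ and $k$. The scalar is the same for all crossings, so we can compute it on the unknot. In particular, the asymptotics of general $6j$-symbols \cite{TW} are not needed.

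Section \ref{sec:state} reduces both theorems to a statement about the sequence $J_n$. Section \ref{sec:top} expresses the Chern--Simons invariant and the torsion in terms of the action of the braid on a symplectic manifold. Section \ref{sec:braids} introduces the Wilson lines and localizes the trace. Section \ref{sec:proof} completes the proof and treats the $q$-difference relations.

\section{Knot state}\label{sec:state}

\subsection{Jones polynomials and theta functions}

Put $\hbar=\pi/k$, $H=\operatorname{diag}(1,-1)$ and
$$j_k(n)=\sin(\hbar)\,J_n\bigl(-e^{i\hbar/2}\bigr).$$
This is an odd function of $n$, and $j_k(n+k)=-j_k(n)$ by \cite[Proposition 2.1]{CM2}. It is bounded by a power of $k$, see \eqref{eq:markov}.

Let $\mu,\lambda$ be a meridian and a longitude. The plane $E=H_1(\Sigma,\R)$ covers $\mo(\Sigma)$. We use linear coordinates $(\theta,\ell)$ on $E$ in which a point is the representation $\mu\mapsto e^{i\theta H}$, $\lambda\mapsto e^{i\ell H}$. The lines $\theta=\text{const}$ are parallel to $\mu$. Let $\ft$ be the section of $L_{\CS}$ over $E$ which is flat along these lines, and which on the line $\ell=0$ is the Chern--Simons invariant of the abelian representations. When $\theta=n\hbar$, the section $\ft^k$ is periodic in $\ell$.

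The knot state is
\begin{equation}\label{eq:state}
Z_k(E_K)=k^{-1/2}\sum_{n\in\Z/2k\Z}j_k(n)\,\Psi_n ,
\end{equation}
where $(\Psi_n)$ is an orthonormal basis of theta functions. By \cite[Proposition 3.2]{CM1}, we have locally and up to exponentially small terms
\begin{equation}\label{eq:theta}
\Psi_n=(k/2\pi)^{1/4}\;\ft_n^k\otimes\Omega_\mu .
\end{equation}
Here $\ft_n$ is the holomorphic section which agrees with $\ft$ on the line $\theta=n\hbar$, and $\Omega_\mu\in\delta$ satisfies $\Omega_\mu^2(\mu)=1$.

Several signs below depend on orientations: those of $\ell$, of the symplectic forms and of the crossings. We choose them to agree with each other. The result could differ from the conventions of \cite{CM1,CM2} only by replacing every knot with its mirror image. This is excluded by the trefoil, which is treated in \cite{C1}.

\subsection{Lagrangian sequences}\label{sec:lattice}

We use the semi-classical calculus of \cite{Zw,GS}, with Weyl symbols. All symbols have complete expansions in powers of $\hbar$ and depend smoothly on the parameters. \emph{Negligible} means $O(\hbar^\infty)$, uniformly in the parameters.

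Our functions are defined at the points $x=\hbar c$, where $c$ runs over an affine lattice $\Lambda\subset\R^d$. Let $\Lambda^*$ be the set of $\nu$ such that $\nu\cdot(c-c')\in2\pi\Z$ for all $c,c'\in\Lambda$. The phase space is $\R^d\times\R^d/\Lambda^*$, with coordinates $(x,p)$.

By Poisson summation, a function microlocalized near a point of this space is the restriction of a function on $\R^d$ microlocalized near a chosen lift of the point. This extension is unique up to negligible terms, and it preserves scalar products up to a constant factor. So the usual calculus applies locally. Changing the lift by $\nu\in\Lambda^*$ multiplies the extension by
\begin{equation}\label{eq:chart}
\exp\bigl(i\nu\cdot(x-x_*)/\hbar\bigr),\qquad x_*\in\hbar\Lambda .
\end{equation}
The operator $|c\rangle\mapsto a(\hbar(c+\ep/2))\,|c+\ep\rangle$ has Weyl symbol $a(x)e^{-i\ep\cdot p}$.

Take $\Lambda=\Z$, with coordinates $(\theta,\ell)$. Let $C$ be a small arc, $S$ a primitive of $\ell\,d\theta$ on $C$, and $\varrho$ a positive density on $C$. We say that $f_k(n)$ is \emph{Lagrangian along $C$, with phase $S$ and density $\varrho$}, if it is microlocally a Lagrangian distribution with phase $S$ whose principal symbol is $\varrho^{1/2}$ times an eighth root of unity. When $C$ is a graph over $\theta$, this means
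$$f_k(n)=e^{iS(\theta)/\hbar}\bigl(a_0(\theta)+\hbar a_1(\theta)+\cdots\bigr),\qquad a_0=e^{im\pi/4}(\varrho/|d\theta|)^{1/2}.$$

\begin{lem}\label{lem:bargmann}
The section $\sum f_k(n)\Psi_n$ has the same microsupport as $f_k$. If $f_k$ is Lagrangian as above, then near $C$
$$k^{-1/2}\sum f_k(n)\Psi_n=e^{im\frac\pi4}\,\pi^{-1/2}\Bigl(\frac k{2\pi}\Bigr)^{1/4}F^kg(\cdot,k)+O(k^{-\infty})$$
for some integer $m$. Here $F=e^{iS/\pi}\ft$ on $C$, and $F$ is holomorphic to infinite order along $C$. The section $g(\cdot,k)$ has an expansion in powers of $k^{-1}$, and $g_0^2$ restricts to $\pm\varrho$ on $C$.
\end{lem}

\begin{proof}
By \eqref{eq:theta} and Poisson summation, the sum is locally a Bargmann transform. This gives the first assertion. For the second, write $f_k$ as an oscillatory integral and apply stationary phase with a complex phase. At a point of $C$ the critical point is real, and its $\theta$-coordinate is that of the point. So the critical value gives $F=e^{iS/\pi}\ft$.

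The leading coefficient is a Gaussian integral. Write $\lambda=\zeta\mu$ in the complex structure of $E$, and suppose that $C$ is tangent to $\lambda+s\mu$. Up to an eighth root of unity, the Gaussian integral multiplies \eqref{eq:theta} by $(2k)^{1/2}(\zeta+s)^{-1/2}a_0$. On the vector $\lambda+s\mu$, the form $(\zeta+s)^{-1}\Omega_\mu^2$ takes the value $1$ and $|d\theta|$ takes the value $2\pi$. This is the stated formula. The Gaussian integral depends continuously on the tangent line and on the half-density, so the formula also holds when $C$ is tangent to $\mu$.
\end{proof}

Our main task is to prove the following statement.

\begin{theo}\label{th:seq}
Let $x=(\theta_0,\ell_0)$ with $0<\theta_0<\pi$. If $x\notin r(\mo(E_K))$, then $x$ is not in the microsupport of $j_k$. If $r^{-1}(x)$ consists of finitely many regular representations, then microlocally near $x$
$$j_k=\sum_{\rho\in r^{-1}(x)}k^{d(\rho)}f_{\rho,k},$$
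where $f_{\rho,k}$ is Lagrangian along the image of the arc through $\rho$. Its phase satisfies $e^{iS/\pi}\ft=\CS$. Its density is $\sin^2\theta\,|\Delta(e^{2i\theta})|^{-2}|d\theta|$ if $\rho$ is abelian, and $2^{-7/2}\,\T$ if $\rho$ is irreducible.
\end{theo}

Theorem \ref{th:jones} follows by a partition of unity in $\ell$. For abelian $\rho$, the density above is $2^{-5/2}\T$ by \cite[Section 3.3.2]{CM2}. So Lemma \ref{lem:bargmann} gives Theorem \ref{th:main}, with the stated constants, at every point where $\theta\notin\pi\Z$. Since $F$ is determined to infinite order by its restriction to the curve, the local amplitudes can be glued by a partition of unity. This gives the statement along a whole embedded curve, as required in \cite[Conjecture 4.2]{CM2}.

\subsection{Central representations}

It remains to treat $\theta\in\pi\Z$. Let $\bar J_n$ be $J_n$ divided by its value on the unknot, viewed as a function of $t^4$. Rozansky \cite{Ro} constructed symmetric Laurent polynomials $P_j$, with $P_0=1$, such that
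$$R_{N,n}(\alpha)=\bar J_n(e^{\alpha/n})-\sum_{j<N}\frac{P_j(e^\alpha)}{\Delta(e^\alpha)^{2j+1}}\Bigl(\frac\alpha n\Bigr)^j$$
vanishes to order $N$ at $\alpha=0$. Garoufalidis and L\^e \cite{GL2} proved that $n^NR_{N,n}$ is bounded, uniformly in $n$, on a fixed disc around $0$. By the Schwarz lemma, $R_{N,n}=O(|\alpha/n|^N)$. Taking $\alpha=2i\theta$, we get for $|\theta|$ small
$$j_k(n)=\sin\theta\sum_{j<N}\frac{P_j(e^{2i\theta})}{\Delta(e^{2i\theta})^{2j+1}}(2i\hbar)^j+O(\hbar^N).$$
So near $\theta=0$, the sequence $j_k$ is $\sin\theta$ times a Lagrangian sequence along $\ell=0$, with phase zero. The computation of Lemma \ref{lem:bargmann} gives (i) and (iii) there. The case $\theta=\pi$ follows from $j_k(n+k)=-j_k(n)$.

From now on, $0<\theta<\pi$.

\section{Topological invariants}\label{sec:top}

We fix a braid $\beta$ with $b\geq2$ strands whose closure is $K$. We write $\beta=\sigma_m\cdots\sigma_1$, where each $\sigma_i$ is a standard generator or the inverse of one.

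\subsection{Representation spaces}\label{sec:rep}

Let $B$ be an annulus with $b$ holes, placed along a segment which joins its boundary circles $\gamma_0$ and $\gamma_b$. Parallel circles $\gamma_1,\dots,\gamma_{b-1}$ cut $B$ into pairs of pants, each with one hole.

Consider the flat connections on $B$ which equal $iaH\,d\varphi/2\pi$ near each boundary circle, for some $a\in(0,\pi)$ depending on the circle. Let $\widehat\cN$ be their quotient by the gauge transformations which are trivial near the boundary. It carries the form $\omega=\pi\Omega$, where $\Omega=-\frac1{2\pi}\int\tr(\cdot\wedge\cdot)$ is the Atiyah--Bott form. We denote by $x_j$ the angle of the holonomy around $\gamma_j$, and by $\theta_j$ the angle around the $j$-th hole.

Let $\cN_\theta$ be the reduction of $\widehat\cN$ at $\theta_1=\dots=\theta_b=\theta$. If $C_\theta\subset\su$ is the conjugacy class of angle $\theta$, then
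$$\cN_\theta=\bigl\{(x_0,x_b,u,h)\in(0,\pi)^2\times C_\theta^b\times\su\ :\ e^{ix_0H}u_1\cdots u_b=he^{ix_bH}h^{-1}\bigr\}.$$
This is a circle bundle over the complement of a submanifold of codimension three in $(0,\pi)\times C_\theta^b$. So it is a connected manifold of dimension $2b+2$.

Put $g_j=e^{ix_0H}u_1\cdots u_j$; it has angle $x_j$. Let $\cP_\theta\subset\cN_\theta$ be the open set on which, for every $j$, the elements $g_{j-1}$ and $u_j$ do not commute. Its complement is an analytic set of codimension two. Equivalently, $\cP_\theta$ is defined by the inequalities
\begin{equation}\label{eq:polytope}
|x_{j-1}-x_j|<\theta<x_{j-1}+x_j<2\pi-\theta,\qquad 1\leq j\leq b .
\end{equation}

We now describe the action-angle coordinates of Goldman \cite{Go} and Jeffrey--Weitsman \cite{JW}. In the spherical triangle with sides $x,x',\theta$, let $\alpha$ be the angle opposite to $\theta$. Set
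$$L^\pm(x,x')=e^{\mp ixH/2}\begin{pmatrix}\cos\frac\alpha2&-\sin\frac\alpha2\\ \sin\frac\alpha2&\cos\frac\alpha2\end{pmatrix}e^{\pm ix'H/2}.$$
Then $L^-=e^{ixH}L^+e^{-ix'H}$, and $L^+(L^-)^{-1}$ has trace $2\cos\theta$ by the law of cosines. So $L^\pm$ are the holonomies of the flat connection on a pair of pants with angles $x,x',\theta$, along the two arcs which pass on either side of the hole. Since $L^-$ is the complex conjugate of $L^+$, we can take this connection to be invariant under the reflection of the pants composed with complex conjugation.

Glue these connections, with a twist $p_j$ along $\gamma_j$ and a twist $\ell_j$ at the $j$-th hole. For $s\in\{+,-\}^b$, consider the arc from $\gamma_0$ to $\gamma_b$ which passes on the side $s_j$ of the $j$-th hole. The holonomy along it is
\begin{equation}\label{eq:hol}
w^s=e^{-ip_0H}L^{s_1}(x_0,x_1)\,e^{-ip_1H}\cdots L^{s_b}(x_{b-1},x_b)\,e^{-ip_bH}.
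\end{equation}
The actions $X=(x_j,\theta_j)$ and the angles $P=(p_j,\ell_j)$ are coordinates on the part of $\widehat\cN$ where all the pants are irreducible. The twists are the Hamiltonian flows of the actions \cite{Go}, and $\{P=0\}$ is Lagrangian by the reflection symmetry. Hence $\omega=\sum dX\wedge dP$, for a suitable orientation of $B$. The periods of $P$ are generated by the vectors
\begin{equation}\label{eq:periods}
\pi\bigl(\pm\partial_{p_{j-1}}\pm\partial_{p_j}\pm\partial_{\ell_j}\bigr).
\end{equation}
Thus $\cP_\theta$ is the product of the polytope \eqref{eq:polytope} with the torus $\R^{b+1}/\Lambda^*$, where $\Lambda^*=\{\pi v:v\in\Z^{b+1},\ \sum v_j\text{ even}\}$.

Each $\sigma_i$ acts on $B$ by exchanging two holes. We compose it with the Dehn twist around one of these holes which cancels its writhe. Then $\beta$ acts on $\widehat\cN$ and on $\cN_\theta$, preserving $\omega$. On $\cN_\theta$ it leaves $x_0,x_b,h$ unchanged and acts on $u$ by Artin's formulas. So a point is fixed if and only if $u$ is a representation of $\pi_1(E_K)$. The \emph{abelian points} $u_1=\dots=u_b$ are fixed by all the $\sigma_i$.

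Let $\cP_{\theta,\beta}$ be the set of points $z$ such that $z,\sigma_1z,\dots,\beta z$ all lie in $\cP_\theta$. It is connected, because its complement has codimension two.

\subsection{Chern--Simons invariants}\label{sec:cs}

Take $z\in\cP_{\theta,\beta}$ and lift it to $\widehat\cN$. Choose determinations $P$ and $P'$ of the angles at this lift and at its image by $\beta$. The total twist $\ell=\sum\ell_j'-\sum\ell_j$ does not depend on the lift. Since $\beta$ preserves $\omega$, the form
$$\eta=P'\cdot dX'-P\cdot dX=p'\cdot dx'-p\cdot dx+\ell\,d\theta$$
is closed in the variables $(z,\theta)$.

At a fixed point we always choose $p'=p$. Then $\ell$ is the angle coordinate of the longitude, so that $(\theta,\ell)$ represents $r(\rho)$, where $\rho$ is the class of $u$. The abelian points of $\cP_\theta$ form a connected set, on which we can take $\ell=0$; then $\eta$ vanishes on it.

An \emph{action} of $\beta$ is a local primitive $\cS$ of $\eta$ obtained by continuation along a path in $\cP_{\theta,\beta}$, starting from an abelian point with the value $0$. When we add a period $\nu$ to $P'$, we add $\nu\cdot X'$ to $\cS$. When we add it to $P$, we subtract $\nu\cdot X$. The sum of the actions of the $\sigma_i$, taken along the successive images of a path, is an action of $\beta$.

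\begin{prop}\label{prop:cs}
At a fixed point corresponding to $\rho$, we have $\CS(\rho)=e^{i\cS/\pi}\,\ft(\theta,\ell)$.
\end{prop}

\begin{proof}
Lift the path which defines $\cS$ to a path $z(s)$ in $\widehat\cN$. The braid permutes the holes cyclically. So we may assume that $\beta z(0)=z(0)$, and that $\beta z(1)$ is obtained from $z(1)$ by the twist $\ell$ at the first hole. Let $\Gamma$ be the loop made of $z$, this twist, and $\beta z$ traversed backwards. An integration by parts gives
$$\cS=\oint_\Gamma X\cdot dP .$$

Each circle \eqref{eq:periods} collapses over a facet of the polytope, where the $j$-th pair of pants becomes abelian. On this facet the corresponding combination $\pm x_{j-1}\pm x_j\pm\theta$ is $0$ or $\pm2\pi$. Since these circles generate the fundamental group of the torus, $\Gamma$ bounds a disc $D$ in $\widehat\cN\cap\{\theta_j=\theta\}$ such that
$$\int_D\omega\equiv\cS\pmod{2\pi^2}.$$

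Parametrize $D$ by a square, with $D(s,0)=z(s)$ and $D(s,1)=\beta z(s)$, and lift it to a family $A_{s,t}$ of flat connections on $B$. For each $s$ we get a connection $\mathbb A_s$ on the mapping torus of $\beta$. Fill the two tori swept out by $\gamma_0$ and $\gamma_b$ so that the $t$-circles bound discs. The resulting manifold is $E_K\#(S^1\times S^2)$. Extend $\mathbb A_s$ to the two solid tori as $iaH\,d\varphi/2\pi$, where $a$ is a function on the meridian disc. These extensions contribute nothing to $\tr(F\wedge F)$.

The restriction of $\mathbb A_s$ to $\Sigma$ does not depend on $s$. On the mapping torus, the curvature of the family is $ds\wedge\partial_sA+dt\wedge\partial_tA$. So Stokes' formula gives
$$\CS(\mathbb A_1)=\exp\Bigl(i\int_D\Omega\Bigr)\CS(\mathbb A_0)=e^{i\cS/\pi}\,\CS(\mathbb A_0).$$
The connection $\mathbb A_0$ is flat, and it is abelian on $E_K$. The connection $\mathbb A_1$ is flat with holonomy $\rho$ on $E_K$, except in a collar of $\Sigma$. In this collar it is diagonal and runs through the segment from $(\theta,\ell)$ to $(\theta,0)$. Such a collar acts on $L_{\CS}$ by parallel transport \cite{RSW}. In both cases the summand $S^1\times S^2$ contributes nothing, because its holonomy can be deformed to the trivial one. The result follows from the definition of $\ft$.
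\end{proof}

\subsection{Reidemeister torsion}\label{sec:torsion}

Let $\rho$ be regular. The fixed points for which $u$ is conjugate to $\rho$ form a manifold $\cF_\rho\subset\cN_\theta$. It has dimension $4$ if $\rho$ is abelian and $5$ otherwise.

At a point of $\cF_\rho\cap\cP_\theta$, let $F\subset T\subset\widehat T$ be the tangent spaces to $\cF_\rho$, to $\cN_\theta$ and to $\bigcup_\theta\cN_\theta$. The kernel of $1-d\beta:\widehat T\to T$ is an extension of $H^1_\rho$ by $F$. The image is contained in the symplectic orthogonal $F^\omega$, because $\eta$ is closed and $\ell$ is constant on $\cF_\rho$. Counting dimensions, we get an exact sequence
\begin{equation}\label{eq:exact}
0\longrightarrow H^1_\rho\longrightarrow\widehat T/F\xrightarrow{\ 1-d\beta\ }F^\omega\longrightarrow0 .
\end{equation}
A density $v$ on $F$, together with the Liouville density, induces densities on $T/F$ and on $F^\omega$; for the latter we use $T/F^\omega\simeq F^*$. With $|d\theta|$ and \eqref{eq:exact}, they define a density $\tau_v$ on $H^1_\rho$. The product
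$$dm=v\otimes\tau_v^{1/2}$$
does not depend on $v$. It is the density which occurs in the trace formula. We now relate it to the torsion, normalized as in \cite[Section 3.3]{CM2}.

Let $\g$ be the Lie algebra of $\su$, with the norm $\tr(\xi^*\xi)^{1/2}$, and let $\Phi(u)=u_1\cdots u_b$. If $\rho$ is irreducible, then $T/F=T_uC_\theta^b/\g$ and $F^\omega=\ker d\Phi\subset T_uC_\theta^b$. Any density on $T_uC_\theta^b$, together with the Euclidean density on $\g$, induces densities on these two spaces. By \eqref{eq:exact} we obtain a density $\tau$ on $H^1_\rho$, which is independent of the choice. The next lemma is the analogue for closed braids of a theorem of Dubois \cite{Du}.

\begin{lem}\label{lem:torsion}
If $\rho$ is regular and irreducible, then $\T(\rho)=\sqrt2\,\tau$.
\end{lem}

\begin{proof}
The exterior $E_K$ is the mapping torus of a disc with $b$ holes, filled along the axis of the braid. After cancelling the vertical edge with the meridian disc of the filling, its twisted cochain complex is
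$$\g\longrightarrow\g^b\xrightarrow{\ 1-d\beta\ }\g^b\xrightarrow{\ d\Phi\ }\g ,$$
where $\g^b=T_u\su^b$ and the first arrow is infinitesimal conjugation.

The forms $d\theta_j$ identify $\g^b/T_uC_\theta^b$ with $\R^b$, on which $d\beta$ is a cyclic permutation. So $1-d\beta$ maps $\Z^b/\Z(1,\dots,1)$ isomorphically onto the integer vectors with sum zero. It follows that $H^2$ is identified with $\R$ by $\sum d\theta_j$, and that the torsion of the complex is $\tau\otimes|\sum d\theta_j|^{-1}$.

To obtain $\T$, one measures a class in $H^2$ by pairing it with $[\Sigma]$ and with an invariant unit vector. The torus $\Sigma$ is the union of the $b$ tubes swept out by the holes, and $iH$ has norm $\sqrt2$. So this pairing is $\pm\sqrt2\sum d\theta_j$.
\end{proof}

\begin{prop}\label{prop:density}
Let $\chi(x_0,x_1)$ be a function supported in the region \eqref{eq:polytope} for $j=1$, whose support in $\cF_\rho$ is a compact subset of $\cP_\theta$. Put $N(\chi)=\int\chi\sin x_1\,dx_0dx_1$. Then
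$$\int_{\cF_\rho}\chi\,\sin x_b\;dm=N(\chi)\times
\begin{cases}2\pi^2\,|\Delta(e^{2i\theta})|^{-1}|d\theta|^{1/2}&\text{if $\rho$ is abelian,}\\
\pi^3(\sin\theta)^{-1}\,\tau^{1/2}&\text{if $\rho$ is irreducible.}\end{cases}$$
\end{prop}

\begin{proof}
Let $y$ be the angle of $\Phi$. Let $\varphi_0,\varphi_b$ be the parameters of the twists along $\gamma_0,\gamma_b$; they run over a torus of area $2\pi^2$. We will use the following elementary fact. If $g$ is uniformly distributed in $C_{x_0}$, then the angle $x_b$ of $g\Phi$ has law
\begin{equation}\label{eq:law}
\frac{\sin x_b\,dx_b}{2\sin x_0\sin y}.
\end{equation}
The same holds for the angle $x_1$ of $gu_1$, with $\theta$ in place of $y$.

Suppose that $\rho$ is abelian, so that $\sin y=|\sin b\theta|$. By continuity in $\theta$ we may assume that this is not zero. Then $\cF_\rho$ is symplectic, with Liouville density $dx_0\,dx_b\,d\varphi_0\,d\varphi_b$. The action of $d\beta$ on $T/F\simeq\C^{b-1}$ is the reduced Burau representation at $e^{2i\theta}$. Burau's formula \cite{Bi} gives
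$$|\det\nolimits_\R(1-d\beta)|^{1/2}=|\Delta(e^{2i\theta})|\,\frac{\sin y}{\sin\theta}.$$
The density $dm$ is the Liouville density times $|d\theta|^{1/2}$, divided by this number. By \eqref{eq:law}, $\sin x_b\,dx_b/\sin y=\sin x_1\,dx_1/\sin\theta$. This gives the first formula.

Suppose that $\rho$ is irreducible. Up to the twists $\varphi_0,\varphi_b$, a point of $\cF_\rho$ is given by $x_0$ and by the position of $g_0\in C_{x_0}$ relative to $u$. Let $dg$ be the uniform probability on $C_{x_0}$. We claim that
\begin{equation}\label{eq:dm}
\sin x_b\;dm=\pi\sin x_0\;dx_0\,dg\,d\varphi_0\,d\varphi_b\otimes\tau^{1/2}.
\end{equation}
The ratio $dm/\tau^{1/2}$ only compares two choices of densities on $T/F$ and $F^\omega$. So it does not involve $\beta$, and it is defined and continuous wherever $u$ is irreducible. It is therefore enough to check \eqref{eq:dm} where $\Phi$ and $g_0$ do not commute.

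At such a point, let $\varphi\in\R/\pi\Z$ be the twist along the curve which surrounds the $b$ holes. It is the Hamiltonian flow of $y$. Take $v=dx_0\,dx_b\,d\varphi_0\,d\varphi_b\,d\varphi$. There is a symplectic decomposition
$$T=F_0\oplus\langle\partial_\varphi,\partial_y\rangle\oplus R,\qquad F=F_0\oplus\langle\partial_\varphi\rangle,\qquad F^\omega=\langle\partial_\varphi\rangle\oplus R .$$
The density $v$ induces $dy\otimes\operatorname{vol}_R$ on $T/F$ and $d\varphi\otimes\operatorname{vol}_R$ on $F^\omega$.

To compute $\tau$, choose the density on $T_uC_\theta^b$ which induces $dy\otimes\operatorname{vol}_R$ on $T/F$. On the plane of $\g$ orthogonal to the axis of $\Phi$, the map $d\Phi$ is $1-\Ad_\Phi$, which has determinant $4\sin^2y$. Along the axis, $\partial_\varphi$ and $d\Phi(\partial_y)$ both have length $\sqrt2$. So the density induced on $\ker d\Phi$ is $d\varphi\otimes\operatorname{vol}_R/4\sin^2y$.

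Hence $\tau=4\sin^2y\;\tau_v$ and $dm=v\otimes\tau^{1/2}/2\sin y$. Since $dg$ is the product of \eqref{eq:law} with $d\varphi/\pi$, we get \eqref{eq:dm}. Integrating \eqref{eq:dm} with the law of $x_1$ gives the second formula.
\end{proof}

\section{Braids and Wilson lines}\label{sec:braids}

\subsection{The path basis}

We work in the unitary modular category of $U_q(\mathfrak{sl}_2)$ at $q=e^{i\hbar}$, see \cite{KR,Tu}. Its simple objects $V_1,\dots,V_{k-1}$ have quantum dimensions $\sin(\hbar c)/\sin\hbar$. Let $\theta=n\hbar$ and
$$\mathcal H=\bigoplus_{c_0,c_b}\operatorname{Hom}\bigl(V_{c_b},V_{c_0}\otimes V_n^{\otimes b}\bigr).$$
The factor $V_{c_0}$ is the auxiliary strand. The space $\mathcal H$ has an orthonormal basis of paths $|c\rangle=|c_0,\dots,c_b\rangle$, where $V_{c_j}$ is a summand of $V_{c_{j-1}}\otimes V_n$. This condition means that $x=\hbar c$ satisfies \eqref{eq:polytope} and that $c$ belongs to the affine lattice
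$$\Lambda=\{c\in\Z^{b+1}:c_j-c_{j-1}\equiv n-1 \bmod 2\}.$$
The dual lattice is the lattice $\Lambda^*$ of Section \ref{sec:rep}. So the phase space over the open polytope is $\cP_\theta$.

In \eqref{eq:chart} we can take $x_{*,j}=j(\theta-\hbar)$. Then \eqref{eq:chart} becomes $\pm e^{i\hat\nu\cdot X/\hbar}$, where $\hat\nu$ is a period of $P$ which lifts $\nu$. So phases change with the charts in the same way as the actions of Section \ref{sec:cs}.

An endomorphism $Y$ of $V_n^{\otimes b}$ acts on $\mathcal H$. Closing its last $b-1$ strands gives a scalar $\langle Y\rangle$, because $V_n$ is simple. Computing the partial traces in the path basis, we find that for \emph{every} admissible pair $(c_0,c_1)$,
\begin{equation}\label{eq:markov}
\langle Y\rangle=\sum_{c_2,\dots,c_b}\frac{\sin x_b}{\sin x_1}\,\langle c|Y|c\rangle .
\end{equation}
Let $U_\beta=U_{\sigma_m}\cdots U_{\sigma_1}$ be the unitary operator of the braid, where each crossing is multiplied by the scalar which cancels its writhe. Then
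\begin{equation}\label{eq:jU}
j_k(n)=\sin\theta\;\langle U_\beta\rangle .
\end{equation}
We average \eqref{eq:markov} with the weight $\chi\sin x_1$, where $\chi(x_0,x_1)\geq0$ is a non-zero smooth function compactly supported in the admissible region. This gives
\begin{equation}\label{eq:average}
\langle Y\rangle=\frac{2\hbar^2}{N(\chi)}\,\tr\bigl(\chi\sin(x_b)\,Y\bigr)+O(\hbar^\infty)\|Y\| .
\end{equation}

\subsection{Wilson lines}

For $s\in\{+,-\}^b$ and $\ep,\ep'=\pm1$, define an operator on $\mathcal H$ as follows. Add a strand $V_2$ on the right. Move it across the strands $V_n$, passing over or under the $j$-th one according to $s_j$. Then compose with the isometry $V_{c_b+\ep'}\to V_{c_b}\otimes V_2$ and with the projection $V_{c_0}\otimes V_2\to V_{c_0+\ep}$.

Its matrix elements are products of $b$ weights, one for each crossing. A crossing changes a path $(a,c,c+\ep')$ for $V_n\otimes V_2$ into a path $(a,a+\ep,c+\ep')$ for $V_2\otimes V_n$. Its weight is a phase times a $6j$-symbol with one color equal to $2$, which is given by a product formula \cite{KR}. With the usual signs for the basis, and using the half-angle formulas of spherical trigonometry, this weight is
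$$\Bigl(\frac{\sin\bar x\,\sin\bar x'}{\sin(\hbar a)\,\sin(\hbar(c+\ep'))}\Bigr)^{1/2}L^\pm(\bar x,\bar x')_{\ep\ep'},\qquad \bar x=\hbar\bigl(a+\tfrac\ep2\bigr),\quad\bar x'=\hbar\bigl(c+\tfrac{\ep'}2\bigr).$$
In the product of the square roots, each index $0<j<b$ contributes a factor $1+O(\hbar^2)$. The two remaining factors depend only on $c_0$ and $c_b$. We divide by them and call the result $W^s_{\ep\ep'}$.

Thus $W^s_{\ep\ep'}$ is a difference operator of bounded range. Over $\cP_\theta$ it is pseudodifferential, with Weyl symbol
\begin{equation}\label{eq:symbolW}
w^s_{\ep\ep'}+O(\hbar^2),
\end{equation}
where $w^s$ is the holonomy \eqref{eq:hol}.

Let $\sigma$ be the generator which exchanges the strands $j$ and $j+1$. It preserves the arcs with $s_j=s_{j+1}$. Of the two patterns with $s_j\neq s_{j+1}$, it sends one to the other. For these three patterns, the Yang--Baxter equation gives
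\begin{equation}\label{eq:YB}
U_\sigma W^s_{\ep\ep'}=W^{\sigma(s)}_{\ep\ep'}U_\sigma .
\end{equation}

We also need closed Wilson lines. Links colored by $V_2$ in the complement of the $b+1$ strands act on $\mathcal H$ by uniformly bounded operators. This defines a $*$-representation of the skein algebra $\cA$ of the punctured disc over $\C[q^{\pm1/2}]$. Conjugation by a braid is induced by an automorphism of $\cA$. The quotient $\cA/(q^{1/2}-1)$ is the ring of functions on the $\operatorname{SL}_2(\C)$-character variety of the free group generated by $g_0,u_1,\dots,u_b$, see \cite{Bu,PS}. We call the image of an element in this quotient its \emph{symbol}. Three facts will be used.
\begin{enumerate}
\item[(a)] A commutator in $\cA$ is $q^{1/2}-1$ times an element of $\cA$.
\item[(b)] The operator $2\cos x_j$ is the loop along $\gamma_j$.
\item[(c)] For each word $\gamma$ in the free group, some element of $\cA$ has symbol $\tr\gamma$ and norm at most $2$.
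\end{enumerate}
For (c), let a strand $V_2$ travel along $\gamma$. This pure braid is unitary. Closing the strand is a partial trace, which is $2\cos\hbar$ times a conditional expectation.

For $J\subset\{1,\dots,b\}$, let $T_J\in\cA$ be the self-adjoint part of the loop around the strands in $J$. It is an endomorphism of $V_n^{\otimes b}$, and its symbol is $t_J=\tr\prod_{j\in J}u_j$. The functions $t_J$ separate the conjugacy classes of $u$. A \emph{cutoff} is a product $\Pi=\prod_Jf_J(T_J)$, taken in a fixed order, with smooth functions $f_J$. Its \emph{support} is the product of the supports of the $f_J$.

\begin{lem}\label{lem:cutoff}
Over $\cP_\theta$, a cutoff is a pseudodifferential operator with principal symbol $\prod f_J(t_J)$. It is microlocally negligible outside its support.
\end{lem}

\begin{proof}
The loop around $J$ is obtained by joining two lines $s,s'$ which differ exactly on $J$. So it is a sum of the operators $(W^{s'}_{\ep\ep'})^*W^s_{\ep\ep'}$, with coefficients $1+O(\hbar)$ which are symbols in $x_0,x_b$. Hence $T_J$ has bounded range and is pseudodifferential over $\cP_\theta$, with principal symbol $t_J$.

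Let $\psi(x)$ be compactly supported in the open polytope. Choose a self-adjoint pseudodifferential operator $T'$ of bounded range on the whole lattice which agrees with $T_J$ near the support of $\psi$. There is $\epsilon>0$ such that $T_J^l\psi=T'^l\psi$ for $l\leq\epsilon k$. So $(e^{isT_J}-e^{isT'})\psi$ is negligible for $|s|\leq\sqrt k$. By Fourier inversion, $(f(T_J)-f(T'))\psi$ is negligible. We conclude by the usual functional calculus.
\end{proof}

\subsection{Localization of the trace}

The next lemma holds on the whole of $\mathcal H$, including near the boundary of the polytope.

\begin{lem}\label{lem:soft}
Let $T_1,\dots,T_r\in\cA$ be self-adjoint, with symbols $t_i$. Let $Q=\prod f_i(T_i)$, with $f_i$ smooth. Suppose that no $\su$-character fixed by $\beta$ satisfies $t_i\in\operatorname{supp}f_i$ for all $i$. Then $\tr(\sin(x_b)\,U_\beta Q)$ is negligible.
\end{lem}

\begin{proof}
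The operator $\sin x_b$ commutes with $U_\beta$ and with $\cA$, and $\dim\mathcal H\leq k^{b+1}$. So this factor plays no role, and an operator with negligible norm has negligible trace.

Let $T\in\cA$ be self-adjoint. By (a) and Duhamel's formula for $e^{isT_i}$, we have $\operatorname{ad}_T^NQ=O(\hbar^N)$ for all $N$. If $f$ and $f'$ have disjoint compact supports, then $f(s)f'(s')/(s-s')^N$ is smooth. Writing it as a Fourier integral, we get
\begin{equation}\label{eq:disjoint}
f(T)\,Q\,f'(T)=O(\hbar^\infty).
\end{equation}
This holds for any product $Q$ of the above form. Consequently, if $f=1$ near the support of $f_i$, then $f(T_i)Q$ and $Qf(T_i)$ both equal $Q$ up to negligible terms.

We now insert partitions of unity. We may assume that the family $(T_i)$ contains a set of elements whose symbols generate the ring of characters, as well as their conjugates by $U_\beta$. By compactness, we may also assume that each $f_i$ is supported within a distance $\epsilon$ of a number $a_i$, where $\epsilon$ is as small as we wish in terms of $a=(a_i)$. There are two cases.

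Suppose that $a$ is not the value of $(t_i)$ at any $\su$-character. We claim that $Q$ is negligible when $\epsilon$ is small. Otherwise, for each $\epsilon$, some such $Q$ has norm at least a fixed power of $\hbar$ along a subsequence. By the consequence of \eqref{eq:disjoint}, its range then contains unit vectors $e$ with $\|(T_i-a_i)e\|\leq2\epsilon$ for all $i$. Let $\epsilon\to0$ and $k\to\infty$. For $T\in\cA$, the numbers $\langle Te,e\rangle$ converge, and the limit is a multiplicative function of the symbol of $T$. So it defines a character at which $t_i=a_i$. All its traces are bounded by (c), so it is an $\su$-character. This is a contradiction.

Otherwise $a$ comes from an $\su$-character, which is not fixed by $\beta$. Then there are indices $i,i'$ with $T_{i'}=U_\beta T_iU_\beta^{-1}$ and $a_i\neq a_{i'}$. For $\epsilon$ small, choose $f$ equal to $1$ near $\operatorname{supp}f_i$ and to $0$ near $\operatorname{supp}f_{i'}$. Up to negligible terms,
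$$\tr(\sin(x_b)U_\beta Q)=\tr(\sin(x_b)U_\beta f(T_i)Q)=\tr(\sin(x_b)U_\beta Qf(T_{i'})).$$
The last trace is negligible by \eqref{eq:disjoint}.
\end{proof}

We can now use the freedom in the choice of $\chi$.

\begin{prop}\label{prop:local}
Let $\rho_0\in\mo(E_K)$ be non-central. There exist a function $\chi$ as in \eqref{eq:average}, supported in a small rectangle, and a function $\psi(x)$ compactly supported in the open polytope, with the following properties. If $\theta$ is close to $\theta(\rho_0)$ and the representations in the support of a cutoff $\Pi$ are all close enough to $\rho_0$, then
\begin{equation}\label{eq:local}
\langle U_\beta\Pi\rangle=\frac{2\hbar^2}{N(\chi)}\tr\bigl(\chi\sin(x_b)\;\psi U_{\sigma_m}\psi\cdots\psi U_{\sigma_1}\psi\;\Pi\bigr)+O(\hbar^\infty).
\end{equation}
Moreover, $\psi=1$ near the successive images of the fixed points which lie in the supports of $\chi$ and $\Pi$.

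If the support of $\Pi$ contains no representation of $\pi_1(E_K)$, then $\langle U_\beta\Pi\rangle$ is negligible.
\end{prop}

\begin{proof}
Represent $\rho_0$ by a tuple $u$, and let $g_0$ vary in $\su$. At a given stage of the braid, the $j$-th pair of pants is abelian if and only if $g_0a$ commutes with $a'$. Here $a,a'$ are elements which depend only on $u$, and $a'$ is conjugate to the meridian. Since $a'$ is not central, this condition confines $g_0$ to a circle.

The image of these finitely many circles under $g_0\mapsto(x_0,x_1)$ is a compact set of measure zero. Choose $\chi=\chi_0(x_0)\chi_1(x_1)$ supported in a small admissible rectangle which avoids it. By compactness, the fixed points in the support of $\chi$ with $u$ close to $\rho_0$ stay over a compact subset of the open polytope, at every stage of the braid. Choose $\psi$ equal to $1$ near this subset. We take it to be a finite sum of products of smooth functions of the $2\cos x_j$.

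By \eqref{eq:average}, the error in \eqref{eq:local} is a sum of traces in which one factor $\psi$ is replaced by $1-\psi$. By (b), these are sums of traces of the form considered in Lemma \ref{lem:soft}. No fixed \emph{point} of $\beta$ lies in the supports of all their factors.

To pass from fixed points to fixed characters, add one more unbraided strand $V_n$ on the left. The paths become $(c_{-1},c_0,\dots,c_b)$. Insert a bump function of $x_{-1}$, supported where the triangle $(x_{-1},x_0,\theta)$ is non-degenerate. Up to negligible terms, this multiplies each trace by a constant times $\hbar^{-1}$. The braid fixes the two generators $g_{-1}$ and $u_0$, which do not commute. So if $\beta$ conjugates a representation, the conjugating element is central and the representation is fixed. Thus Lemma \ref{lem:soft} applies and proves \eqref{eq:local}. The last assertion is proved in the same way, with any small rectangle.
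\end{proof}

\section{The state of a closed braid}\label{sec:proof}

\subsection{Fourier integral operators}

Let $\kappa$ be a symplectomorphism between open subsets of $\cP_\theta$, depending smoothly on $\theta$. We call a Fourier integral operator associated with $\kappa$ \emph{normalized} if its principal symbol is the Liouville half-density times an eighth root of unity. Its phase is a function $\cS(z,\theta)$ on the graph of $\kappa$, whose differential has the form $p'\cdot dx'-p\cdot dx+\ell\,d\theta$. Products and adjoints of normalized operators are normalized, and phases add under composition.

A \emph{unit} is a symbol $C(\theta,\hbar)$ whose leading term is an eighth root of unity. A normalized operator multiplied by a unit is normalized, with the same phase.

We use the trace formula with a parameter. It is a case of the clean composition theorem of Duistermaat and Guillemin \cite{DG}; see \cite{GS} for the semi-classical version. Let $G$ be normalized, and let $A$ be a pseudodifferential operator with compact microsupport and principal symbol $a$. We regard $\tr(AG)$ as a function of $\theta$.
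\begin{enumerate}
\item[(T1)] Its microsupport is contained in the set of values of $(\theta,\ell)$ at the fixed points of $\kappa$ which lie in the microsupport of $A$.
\item[(T2)] Suppose that the equation $\kappa(z)=z$ in $(z,\theta)$ cuts out a manifold cleanly. Suppose also that $(\theta,\ell)$ fibers this manifold over a curve $C$, with connected fibers of dimension $f$. Then $\tr(AG)$ is $(2\pi\hbar)^{-f/2}$ times a Lagrangian distribution along $C$ with phase $\cS$. Its principal symbol is an eighth root of unity times the integral of $a\,dm$ over the fiber, with $dm$ defined as in Section \ref{sec:torsion}.
\end{enumerate}
For $\kappa=\beta$, the hypotheses of (T2) hold near a regular representation. Cleanness is the exact sequence \eqref{eq:exact}, and $r$ is an immersion there \cite[Section 3.1.2]{CM2}. The part of $\cF_\rho$ which lies over a rectangle in $(x_0,x_1)$ is a torus bundle, so it is connected.

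\subsection{The elementary braid}

\begin{prop}\label{prop:fio}
Let $\sigma$ be a standard generator or its inverse. Over $\cP_\theta\times\cP_\theta$, the kernel of $U_\sigma$ is microlocally negligible away from the graph of $\sigma$. Near each point of the graph, $U_\sigma$ is a normalized Fourier integral operator whose phase is any given action of $\sigma$.
\end{prop}

\begin{proof}
By taking adjoints, it is enough to treat a generator. The $j$-th generator changes only $c_j$, and its matrix depends only on $c_{j-1},c_j,c_{j+1}$. Likewise, by \eqref{eq:hol}, the classical map involves only these three actions and their angles. So we may assume that $b=2$. We fix $\theta_0$ and let $\theta$ vary in a small neighborhood of it.

\emph{Step 1: the microsupport.} The operator $U_\sigma$ is unitary, commutes with $x_0$ and $x_2$, and satisfies \eqref{eq:YB}. Taking real and imaginary parts, we obtain relations
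\begin{equation}\label{eq:intertwine}
A_i'U_\sigma-U_\sigma A_i=0,
\end{equation}
where $A_i$ and $A_i'$ are self-adjoint operators of bounded range. By \eqref{eq:symbolW}, their subprincipal symbols vanish. Their principal symbols $a_i,a_i'$ extend to $\cN_\theta$ and satisfy $a_i=a_i'\circ\sigma$.

The three arcs in \eqref{eq:YB}, together with $\gamma_0$, generate the fundamental groupoid of $B$ with one base point on $\gamma_0$ and one on $\gamma_2$. So the functions $a_i$ embed $\cN_\theta$ in a Euclidean space, and so do the $a_i'$. We view \eqref{eq:intertwine} as a system of equations on the kernel, with principal symbols $a_i'(z')-a_i(z)$. It is elliptic away from the graph of $\sigma$. This proves the first assertion.

\emph{Step 2: the local form.} Near a point of the graph, select six of these equations whose principal symbols have independent differentials. Conjugate them by a Fourier integral operator which sends the graph to the zero section of $T^*\R^6$. Dividing the symbols by the momenta, order by order in $\hbar$, we bring the system to the form
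$$\partial_{y_l}G=r_l(y,\theta,\hbar)\,G+O(\hbar^\infty),\qquad 1\leq l\leq6,$$
where the $r_l$ are symbols. Integrating along the rays from the origin, we see that $G$ is $G(0)$ times an elliptic symbol.

So the kernel is a number, depending on $k$ and $n$, times an elliptic Lagrangian distribution on the graph. Since the subprincipal symbols vanish, the transport equations say that its principal symbol is invariant under the Hamiltonian vector fields of the $a_i$. These fields span the tangent space and preserve the Liouville half-density. Thus, microlocally near each point $z$ of the graph,
$$U_\sigma=C_z(k,n)\,G_z ,$$
where $G_z$ is normalized and $C_z$ is polynomially bounded. A phase is determined by the graph up to a function of $\theta$, which can be absorbed in $C_z$. So we may take the phase of $G_z$ to be the given action.

Suppose that two such neighborhoods overlap, and that the two actions continue each other. Comparing the amplitudes at a common point, we find that $C_{z'}$ is a unit times $C_z$, up to negligible terms. A change of chart only introduces a sign, by the remark made on \eqref{eq:chart} in Section \ref{sec:braids}.

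\emph{Step 3: the unknot.} The closure of $\sigma$ is the unknot, so $\langle U_\sigma\rangle=1$. All the fixed points of $\sigma$ are abelian. Choose the zero action near each of them. By Step 2, on the connected compact set of abelian points over the support of $\chi$, all the numbers $C_z$ are unit multiples of a single number $C$.

We now apply \eqref{eq:local}, (T2) with $f=4$, and Proposition \ref{prop:density} with $\Delta=1$. Since
$$\frac{2\hbar^2}{N(\chi)}\cdot\frac{2\pi^2N(\chi)}{(2\pi\hbar)^2}=1,$$
we obtain that $\langle U_\sigma\rangle$ is $C$ times a unit, up to negligible terms. Therefore $C$ is a unit.

Any action is obtained by continuation along a path from an abelian point. Covering this path by finitely many neighborhoods and using Step 2, we conclude that every $C_z$ is a unit.
\end{proof}

\subsection{End of the proof}

We now prove Theorem \ref{th:seq}. Fix $x=(\theta_0,\ell_0)$ and let $\theta$ vary near $\theta_0$. A product of partitions of unity in the variables $t_J$ gives cutoffs with $\sum_l\Pi_l=1$. By \eqref{eq:jU},
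$$j_k(n)=\sum_l\sin\theta\;\langle U_\beta\Pi_l\rangle .$$
Since $\mo(E_K)$ is compact, we can take the partitions so fine that Proposition \ref{prop:local} applies to every term. Each term has its own functions $\chi$ and $\psi$.

By Proposition \ref{prop:fio} and Lemma \ref{lem:cutoff}, the operator in \eqref{eq:local} is a pseudodifferential operator times a normalized operator associated with $\beta$. Its phase is an action of $\beta$. At a fixed point, $(\theta,\ell)$ is the restriction to $\Sigma$ of the corresponding representation. So by (T1), the microsupport of the $l$-th term is contained in the image by $r$ of the representations in the support of $\Pi_l$. This proves the first assertion.

Suppose now that $r^{-1}(x)$ consists of finitely many regular representations. Choose the partitions of unity so that each of their functions is identically $0$ or $1$ near the values taken at these representations. Then each $\rho\in r^{-1}(x)$ lies in the support of exactly one cutoff $\Pi_\rho$, whose symbol is $1$ near $\rho$. If the partitions are fine enough, this support meets $\mo(E_K)$ only in a small arc through $\rho$. The other terms are microlocally negligible at $x$.

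Apply (T2) to the term $\Pi_\rho$. Near the fixed points over $\rho$, the principal symbol of the pseudodifferential factor is $\chi\sin x_b$. We obtain a Lagrangian sequence along the image of the arc. By Proposition \ref{prop:cs}, its phase satisfies $e^{i\cS/\pi}\ft=\CS$. Up to an eighth root of unity, its symbol is given by Proposition \ref{prop:density}. If $\rho$ is abelian, it is
$$\sin\theta\cdot\frac{2\hbar^2}{(2\pi\hbar)^2}\cdot\frac{2\pi^2\,|d\theta|^{1/2}}{|\Delta(e^{2i\theta})|}=\frac{\sin\theta}{|\Delta(e^{2i\theta})|}\,|d\theta|^{1/2}.$$
If $\rho$ is irreducible, then by Lemma \ref{lem:torsion} it is
$$\sin\theta\cdot\frac{2\hbar^2}{(2\pi\hbar)^{5/2}}\cdot\frac{\pi^3\,\tau^{1/2}}{\sin\theta}=\Bigl(\frac{k\tau}8\Bigr)^{1/2}=k^{1/2}\bigl(2^{-7/2}\,\T\bigr)^{1/2}.$$
This proves Theorem \ref{th:seq}, and with it Theorems \ref{th:jones} and \ref{th:main}. \qed

\subsection{Torsion and transport equation}

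Define operators on sequences by $(Mf)_n=t^{2n}f_n$ and $(Lf)_n=f_{n+1}$. Consider a relation
\begin{equation}\label{eq:qdiff}
P(M,L,t)\,J_n=R(t,t^{2n}),
\end{equation}
where $P$ and $R$ are Laurent polynomials. Every knot satisfies non-trivial relations of this kind \cite{GL1}. At $t=-e^{i\hbar/2}$, the operator $P$ has a Weyl symbol $f_0+\hbar f_1+\cdots$, with $f_0(\theta,\ell)=P(e^{i\theta},e^{i\ell},-1)$. Let
$$\Xi=(\partial_\ell f_0)\,\partial_\theta-(\partial_\theta f_0)\,\partial_\ell$$
be the Hamiltonian vector field of $f_0$.

\begin{cor}\label{cor:transport}
Let $K$ be any knot, and let $\rho$ be a regular irreducible representation such that $r^{-1}(r(\rho))=\{\rho\}$. Let $C$ be the image of a small arc through $\rho$. For every relation \eqref{eq:qdiff}, the function $f_0$ vanishes on $C$. So the irreducible factor of the $A$-polynomial which vanishes on $C$ divides $P(M,L,-1)$. Moreover, the torsion satisfies along $C$ the equation
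$$\mathcal L_\Xi\,\T+2if_1\,\T=0 .$$
\end{cor}

\begin{proof}
Every point of the line $\ell=0$ is the restriction of an abelian representation, so $r(\rho)$ is not on this line. The right-hand side of \eqref{eq:qdiff} is a symbol in $\theta$, so its microsupport is contained in this line. Hence $Pj_k$ is microlocally negligible near $r(\rho)$.

By Theorem \ref{th:seq}, $k^{-1/2}j_k$ is Lagrangian along $C$, and its principal symbol is a non-zero constant times $\T^{1/2}$. The leading term of $Pj_k$ gives $f_0=0$ on $C$. The next term gives $\frac1i\mathcal L_\Xi\T^{1/2}+f_1\T^{1/2}=0$, which is the stated equation.
\end{proof}

\end{document}
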